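\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{defi}{Definition}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Cr}{\mathcal{C}}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\n}{\nabla}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\varepsilon}
\newcommand{\vA}{\mathsf{A}}
\newcommand{\vB}{\mathsf{B}}
\newcommand{\vC}{\mathsf{C}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\graph}{graph}

\subjclass[2020]{53A10, 49Q05, 35J47}

\begin{document}
\title[A sharp Bernstein theorem in dimension four]
{A sharp Bernstein theorem for four-dimensional minimal graphs}
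\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an entire minimal graph over $\R^4$, of any codimension, is flat if its Lipschitz constant is less than $\sqrt5$, and that this constant is optimal. The Lawson-Osserman cone is the only nonflat minimal cone that is a graph over $\R^4$ with Lipschitz constant at most $\sqrt5$. It is therefore characterized by its largest Jordan angle alone.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

Moser \cite{m} showed that an entire minimal graph of codimension one with bounded gradient is flat. In higher codimension this remains true in dimensions two and three. It breaks down in dimension four, where Lawson and Osserman \cite{l-o} found a singular minimal cone that is a Lipschitz graph. One would like to know how steep a nonflat entire minimal graph has to be, but the known Bernstein theorems stop well short of this example. Jost, Xin and Yang \cite{j-x-y} approached the gap from the side of the example. The Lawson-Osserman cone has constant Jordan angles, the largest being $\arccos(\sqrt6/6)$, and they characterized it among the coassociative graphs with constant Jordan angles and at most two distinct normal angles.

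In this paper we close the gap in dimension four, with steepness measured by the largest Jordan angle or, equivalently, by the Lipschitz constant. The threshold is exactly $\arccos(\sqrt6/6)$, and the Lawson-Osserman cone is the only nonflat cone at the threshold. The codimension is arbitrary, the angles need not be constant, and no calibration is assumed.

\subsection{Jordan angles and minimal graphs}
Let $\Omega\subset\R^n$ be open and let $f:\Omega\to\R^m$ be locally Lipschitz. We call $f$ a \textit{Lipschitz solution} if $M=\graph f$ is stationary for area in $\Omega\times\R^m$. We call $f:\R^n\to\R^m$ \textit{cone-like} if $f(tx)=tf(x)$ for all $t>0$. Put
$$g_{ij}=\delta_{ij}+\lan f_i,f_j\ran,\qquad (g^{ij})=(g_{ij})^{-1},\qquad v=\sqrt{\det(g_{ij})},$$
where subscripts on $f$ denote partial derivatives. Where a solution is smooth it satisfies the minimal surface equations
\begin{equation}\label{mse}
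\sum_i\partial_i(vg^{ij})=0,\qquad \sum_{i,j}g^{ij}f_{ij}=0,
\end{equation}
and the Laplacian of $M$ is $\Delta_M=\sum g^{ij}\partial_i\partial_j$.

Let $\la_1,\dots,\la_n\ge0$ be the singular values of $df$. The \textit{Jordan angles} between the tangent plane of $M$ and $\R^n$ are $\theta_i=\arctan\la_i$. The two usual measures of steepness are the operator norm of $df$ and the \textit{slope} $v$:
$$\|df\|=\max_i\tan\theta_i,\qquad v=\prod_i\sec\theta_i .$$
On a convex domain, $\sup\|df\|$ is the Lipschitz constant of $f$.

\subsection{The Lawson-Osserman cone and the Bernstein problem}
Let $H:\C^2\to\R\times\C$, $H(z_1,z_2)=(|z_1|^2-|z_2|^2,\,2z_1\bar z_2)$, be the Hopf map. The \textit{Lawson-Osserman cone} is the graph of the cone-like Lipschitz solution
\begin{equation}\label{eta}
\eta:\R^4\to\R^3,\qquad \eta(x)=\frac{\sqrt5}{2}\,\frac{H(x)}{|x|}.
\end{equation}
The singular values of $d\eta$ are $\sqrt5,\sqrt5,\sqrt5/2,0$ at every $x\ne0$, so $\|d\eta\|=\sqrt5$ and $v=9$. The cone is coassociative \cite{h-l}, and it is the tangent cone at infinity of smooth entire minimal graphs \cite{d-y}. Ding and Zhang \cite{d-z} recently proved that its link is rigid under small perturbations in $S^6$. There are infinitely many other graphical minimal cones over $\R^4$ \cite{x-y-z}, while there is no nonflat one over $\R^3$, by a theorem of Barbosa \cite{b} and Fischer-Colbrie \cite{fc}.

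On the positive side, the work of Hildebrandt-Jost-Widman \cite{h-j-w}, Jost-Xin \cite{j-x} and Jost-Xin-Yang \cite{j-x-y2,j-x-y4} led to the theorem that an entire minimal graph with $v\le3$ is flat. Wang \cite{w} proved flatness when the gradient is bounded and $\sup\la_i\la_j<1$ for $i\ne j$. The closest result to ours is that of Ding-Jost-Xin \cite[\S7]{d-j-x}. They weakened Wang's condition, and in terms of the Lipschitz constant alone their theorem gives flatness for $\|df\|\le\sqrt2$. These theorems hold in all dimensions, and they rest on finding a subharmonic function of the Gauss map. The constants $3$ and $\sqrt2$ have a common origin: subharmonicity is lost when two equal singular values pass $\sqrt2$ (see the remark at the end of Section \ref{s2}).

\subsection{Main results}
Our central result concerns cones.

\begin{thm}\label{t1}
Let $f:\R^4\to\R^m$ be a cone-like Lipschitz solution with $\|df\|\le\sqrt5$, that is, with all Jordan angles at most $\arccos(\sqrt6/6)$. Then either $f$ is linear, or
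$$f=\iota\circ\eta\circ A$$
for some $A\in O(4)$ and some linear isometric embedding $\iota:\R^3\to\R^m$.
\end{thm}

It gives the optimal form of Moser's theorem in dimension four, and the corresponding regularity theorem.

\begin{thm}\label{t2}
Let $f:\R^4\to\R^m$ be a smooth entire solution of the minimal surface equations. If $\sup\|df\|<\sqrt5$, then $f$ is affine linear. For every $m\ge3$ there is a smooth entire solution with $\sup\|df\|=\sqrt5$ that is not affine linear.
\end{thm}

\begin{thm}\label{t3}
Let $f:\Omega\subset\R^n\to\R^m$ be a Lipschitz solution with $\|df\|\le L$.

(i) If $n=4$ and $L<\sqrt5$, then $f$ is real analytic and
$$|D^2f(x)|\le \frac{C(m,L)}{\operatorname{dist}(x,\partial\Omega)}.$$

(ii) If $n=4$ and $L=\sqrt5$, then every tangent cone at a singular point is congruent to the Lawson-Osserman cone.

(iii) If $n\ge5$ and $L<\sqrt5$, then the singular set of $f$ has Hausdorff dimension at most $n-5$.
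\end{thm}

\noindent\textbf{Remarks:}
\begin{itemize}
\item For arbitrary $L$ the singular set has dimension at most $n-4$ (see \cite{di}). The product of the Lawson-Osserman cone with $\R^{n-4}$ shows that $\sqrt5$ is optimal in (i) and (iii).

\item For $c\ge0$ the graph of $x\mapsto(cx,\sqrt{1+c^2}\,\eta(x))$ is congruent to the Lawson-Osserman cone. It has constant Jordan angles, Lipschitz constant $\sqrt{5+6c^2}$ and slope $9(1+c^2)^2$. Thus the Lipschitz constants of nonlinear cone-like solutions on $\R^4$ fill exactly $[\sqrt5,\infty)$. The same examples show that the sets of slopes in Problems 1.2 and 1.3 of \cite{j-x-y} are not discrete.

\item Our hypothesis allows slopes up to $36$, but it does not follow from $v<9$. We do not decide whether $9$ is the optimal bound for the slope. Nor do we find the optimal Lipschitz constant in higher dimensions. It does depend on the dimension, since the other two cones of \cite{l-o}, over $\R^8$ and $\R^{16}$, have Lipschitz constants $\sqrt3$ and $\sqrt{17/7}$.
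\end{itemize}

The proof does not use a subharmonic function. In Section \ref{s2} we derive two integral formulas on $S^3$, both quadratic in the second fundamental form. One is a Bochner identity for $|df|^2$, in the tradition of \cite{fc,w}, with a particular weight. The other is of the type used by Cordes \cite{c} for linear equations, and it expresses the fact that the round $S^3$ has no eigenvalue between $3$ and $8$. Neither integrand has a sign. In Section \ref{s3} we show that one linear combination of them is nonnegative whenever $\|df\|\le\sqrt5$. Section \ref{s4} treats the case of equality and deduces the three theorems.

\section{On the second fundamental form of graphical minimal cones}\label{s2}

In this section $f:\R^4\to\R^m$ is a cone-like solution, smooth away from the origin. By adding zero components we may assume $m\ge4$. We write $\mathbf X=(x,f(x))$ for the position vector of $M=\graph f$, $\n$ for the gradient on $M$, and $\Delta$ for the Laplacian of $\R^4$. The norms $|df|$ and $|D^2f|$ are Euclidean (Hilbert-Schmidt) norms. Integrals over the unit sphere $S^3\subset\R^4$ are taken with the round measure. The functions
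\begin{equation}
E:=\tfrac12|df|^2,\qquad J:=v^2\,\frac{|x|^2}{|\mathbf X|^2}
\end{equation}
are homogeneous of degree zero.

\subsection{Two integral formulas}

\begin{lem}\label{boch}
We have
$$\int_{S^3}J\big(\Delta_ME+\lan\n\log v,\n E\ran\big)=0.$$
\end{lem}

\begin{proof}
The vector field $W^i=|\mathbf X|^{-2}v^2\sum_jg^{ij}\partial_jE$ on $\R^4\setminus\{0\}$ is homogeneous of degree $-3$. Its flux is the same through all spheres centered at the origin, and so $\int_{S^3}\operatorname{div}W=0$. Since $f=df(x)$, we have $\partial_i|\mathbf X|^2=2\sum_lg_{il}x^l$. Hence
$$\sum_{i,j}g^{ij}\,\partial_i|\mathbf X|^2\,\partial_jE=2\sum_jx^j\partial_jE=0 .$$
Together with (\ref{mse}) this gives $\operatorname{div}W=|\mathbf X|^{-2}v^2(\Delta_ME+\lan\n\log v,\n E\ran)$.
\end{proof}

\begin{lem}\label{gap}
We have
$$\int_{S^3}\Big(|D^2f|^2-\frac75|\Delta f|^2\Big)\le0 .$$
If equality holds, each component of $f|_{S^3}$ is a sum of spherical harmonics of degrees $1$ and $2$.
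\end{lem}

\begin{proof}
Let $u$ be a component of $f$. Along $S^3$ the Hessian $D^2u$ annihilates the radial direction, and its tangential part is $\operatorname{Hess}_{S^3}u+u\,g_{S^3}$. Write $u|_{S^3}=\sum_du_d$, where $u_d$ is a spherical harmonic of degree $d$, with eigenvalue $\mu_d=d(d+2)$. Bochner's formula on $S^3$ gives $\int|\operatorname{Hess}_{S^3}u|^2=\sum_d(\mu_d^2-2\mu_d)\int u_d^2$. Therefore
$$\int_{S^3}|D^2u|^2=\sum_d(\mu_d-1)(\mu_d-3)\int_{S^3}u_d^2,\qquad
\int_{S^3}(\Delta u)^2=\sum_d(\mu_d-3)^2\int_{S^3}u_d^2,$$
and
$$\int_{S^3}\Big(|D^2u|^2-\frac75(\Delta u)^2\Big)=-\frac25\sum_d(\mu_d-3)(\mu_d-8)\int_{S^3}u_d^2 .$$
The lemma follows because $\mu_d=0,3,8,15,\dots$.
\end{proof}

\subsection{Computation of the integrands}
We combine the two integrands into the function
\begin{equation}\label{T}
\T:=\Delta_ME+\lan\n\log v,\n E\ran+\frac9J\Big(|D^2f|^2-\frac75|\Delta f|^2\Big).
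\end{equation}
By Lemmas \ref{boch} and \ref{gap},
\begin{equation}\label{intT}
\int_{S^3}J\,\T\le0 .
\end{equation}

Fix $x\neq0$, and choose orthonormal coordinates in $\R^4$ and $\R^m$ such that $f^\al_i(x)=\la_i\delta_{i\al}$. Put $\la_\al=0$ for $\al>4$ and $K_\al=1+\la_\al^2$. The vectors $\bar e_i=K_i^{-1/2}\partial_i\mathbf X$ form an orthonormal basis of the tangent space $T$ of $M$, and the vectors $\nu_\al=K_\al^{-1/2}(\partial/\partial y^\al-\la_\al\,\partial/\partial x^\al)$ form one of the normal space. The components $h_\al$ of the second fundamental form in the directions $\nu_\al$ are trace-free, and
\begin{equation}\label{h}
\bar h_{\al,ij}:=h_\al(\bar e_i,\bar e_j)=\frac{f^\al_{ij}}{\sqrt{K_\al K_iK_j}} .
\end{equation}
Define a symmetric operator $\K$ on $T$ and a $T$-valued symmetric form $\beta$ by
\begin{equation}\label{beta}
\K\bar e_i=K_i\bar e_i,\qquad \beta=\sum_{\al=1}^4\la_\al h_\al\,\bar e_\al .
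\end{equation}
The condition $\|df\|\le\sqrt5$ means $1\le\K\le6$.

The radial vector $\xi=\mathbf X/|\mathbf X|$ lies in $T$, and $h_\al(\xi,\cdot)=0$ because $M$ is a cone. In general $\xi$ is not an eigenvector of $\K$. We choose an orthonormal basis $e_1,e_2,e_3$ of $\xi^\perp\subset T$ such that
\begin{equation}\label{k}
\lan\K e_i,e_j\ran=k_i\delta_{ij},
\end{equation}
and we use it to regard $h_\al$ and
\begin{equation}\label{bc}
b_j:=\lan\beta,e_j\ran,\qquad c_j:=\lan\K\beta,e_j\ran\qquad(j=1,2,3)
\end{equation}
as trace-free symmetric $3\times3$ matrices.

For such a matrix $h$ put
\begin{equation}\label{P}
P(h)=\pi_1h_{11}^2+\pi_2h_{22}^2+\pi_3h_{33}^2+p_1h_{23}^2+p_2h_{13}^2+p_3h_{12}^2,
\end{equation}
where, for $\{i,j,l\}=\{1,2,3\}$,
\begin{equation}\label{coef}
\pi_i=\frac{63}5\Big(\frac1{k_j}+\frac1{k_l}-\frac1{k_i}\Big)+k_i\Big(1-\frac{18}{5k_jk_l}\Big),\qquad
p_i=k_j+k_l+\frac{18}{k_i}.
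\end{equation}
On triples of such matrices we define the symmetric bilinear form
\begin{equation}\label{C}
\Cr(b,c)=2\sum_{i,j,l=1}^3b_{j,il}\,c_{l,ij}+\sum_{i=1}^3\Big(\sum_{j=1}^3b_{j,ji}\Big)\Big(\sum_{l=1}^3c_{l,li}\Big).
\end{equation}

\begin{lem}\label{form}
At the point $x$ we have $J=k_1k_2k_3$ and
\begin{equation}\label{T2}
\T=\sum_\al K_\al P(h_\al)+\Cr(b,c).
\end{equation}
\end{lem}

\begin{proof}
Since $\mathbf X=\sum_ix^i\sqrt{K_i}\,\bar e_i$, we have $\lan\K^{-1}\xi,\xi\ran=|x|^2/|\mathbf X|^2$. Cramer's rule gives $J=\det\K\cdot\lan\K^{-1}\xi,\xi\ran=k_1k_2k_3$.

Differentiating the second equation in (\ref{mse}) gives, at $x$,
$$\sum_{i,j}g^{ij}f^\al_{ijl}=2\sum_{i,j}\frac{\la_jf^j_{il}\,f^\al_{ij}}{K_iK_j}.$$
Hence, by (\ref{h}),
\begin{align*}
\Delta_ME&=\sum_{i,j,l}g^{ij}\big(\lan f_{il},f_{jl}\ran+\lan f_{ijl},f_l\ran\big)
=\sum_{\al,i,l}K_\al K_l\bar h_{\al,il}^2+2\sum_{i,j,l}K_l\la_j\la_l\bar h_{j,il}\bar h_{l,ij}\\
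&=\sum_\al K_\al\tr(\K h_\al^2)+2\sum_{i,j,l}\lan\beta(\bar e_i,\bar e_l),\bar e_j\ran\lan\K\beta(\bar e_i,\bar e_j),\bar e_l\ran .
\end{align*}
In the same way,
\begin{gather*}
\bar e_i(\log v)=\sum_j\lan\beta(\bar e_j,\bar e_i),\bar e_j\ran,\qquad
\bar e_i(E)=\sum_l\lan\K\beta(\bar e_l,\bar e_i),\bar e_l\ran,\\
|D^2f|^2=\sum_\al K_\al\tr(\K h_\al\K h_\al),\qquad |\Delta f|^2=\sum_\al K_\al(\tr\K h_\al)^2 .
\end{gather*}
The resulting expression for $\T$ is a complete contraction in the tangent indices, so it can be evaluated in the basis $\xi,e_1,e_2,e_3$. Every basis vector in it occurs as an argument of $\beta$ or of some $h_\al$, and so the terms containing $\xi$ vanish. This gives (\ref{T2}) with
$$P(h)=\sum_{i,j}k_ih_{ij}^2+\frac9{k_1k_2k_3}\Big[\sum_{i,j}k_ik_jh_{ij}^2-\frac75\Big(\sum_ik_ih_{ii}\Big)^2\Big].$$
For trace-free $h$ we have $(\sum_ik_ih_{ii})^2=\sum_i(k_i-k_j)(k_i-k_l)h_{ii}^2$, where $\{i,j,l\}=\{1,2,3\}$. The coefficients (\ref{coef}) follow.
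\end{proof}

\noindent\textbf{Remark.} Suppose that $\la_1=\la_2=\la$, $\la_3=0$, and that the only nonzero components of the second fundamental form are $\bar h_{1,23}=-\bar h_{2,13}=a$. Then $\Delta_ME=2(1+\la^2)(2-\la^2)a^2$, which is negative for $\la>\sqrt2$. On the Lawson-Osserman cone these components are accompanied by $\bar h_{4,11}=\bar h_{4,22}=-\frac12\bar h_{4,33}=a'$, where $\bar e_4=\xi$ and $|a'|=|a|$; see \cite[\S3.4]{j-x-y}. If we keep the Jordan angles of the cone but let $a$ and $a'$ vary independently, the integrands of Lemmas \ref{boch} and \ref{gap} become $1296(a'^2-a^2)$ and $144(a^2-a'^2)$. So the factor $9$ in (\ref{T}) is the only one that can make $\T$ nonnegative.

\section{An algebraic inequality}\label{s3}

This section is linear algebra. We regard (\ref{T2}) as the definition of $\T$, for a symmetric operator $\K$ with $1\le\K\le6$, a unit vector $\xi$, and arbitrary trace-free symmetric forms $h_\al$ on $\xi^\perp$, with the notation (\ref{beta})--(\ref{C}). Then $k=(k_1,k_2,k_3)$ lies in $[1,6]^3$. We call $k$ \textit{exceptional} if it is a permutation of $(6,6,1)$. Our goal is to show that $\T\ge0$, with strict inequality unless $k$ is exceptional or all $h_\al$ vanish.

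\subsection{Reduction to forms in two and three variables}
For $j=1,2,3$ put
\begin{equation}\label{fun}
\begin{aligned}
\rho_j&=\frac{(k_j-1)(6+k_j)}{k_j},&\qquad \tau_j&=\frac{(k_j-1)(6-k_j)}{k_j},\\
\kappa_j&=\frac{(k_j-1)(5k_j+18)}{9k_j-6},&\ep_j&=\frac{2(6-k_j)}{5k_j+18}.
\end{aligned}
\end{equation}
The first lemma eliminates the entries of $\K$ that involve $\xi$.

\begin{lem}\label{cost}
Suppose $1<\K<6$. For $Y\in T$ put $w_j=\lan(6+\K)Y,e_j\ran$ and $z_j=\lan(6-\K)Y,e_j\ran$. Then
\begin{align}
24\lan\K(\K-1)^{-1}Y,Y\ran&\ge\sum_{j=1}^3\Big(\frac{2w_j^2}{\rho_j}+\frac{2z_j^2}{\tau_j}\Big),\label{c1}\\
24\lan\K(\K-1)^{-1}Y,Y\ran&\ge\sum_{j=1}^3\Big(\frac{w_j^2}{\kappa_j}+\frac{5k_j+18}{k_j\tau_j}(z_j-\ep_jw_j)^2\Big).\label{c2}
\end{align}
\end{lem}

\begin{proof}
Let $S$ be a positive definite operator on $T$ with $\lan Se_i,e_j\ran=s_j\delta_{ij}$. Taking $Z'=\sum_js_j^{-1}\lan Z,e_j\ran e_j$ in the inequality $\lan S^{-1}Z,Z\ran\ge2\lan Z,Z'\ran-\lan SZ',Z'\ran$ gives
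\begin{equation}\label{cs}
\lan S^{-1}Z,Z\ran\ge\sum_js_j^{-1}\lan Z,e_j\ran^2\qquad\text{for all }Z\in T.
\end{equation}
The binary forms
$$N_1(r,s)=6r^2-2rs+s^2,\qquad N_2(r,s)=12r^2-9rs+2s^2$$
are positive definite, and for $\sigma=1,2$ we have the identity
$$\frac{5K}{K-1}=\frac{N_\sigma(1,K)}{K-1}+\sigma(6-K).$$
Substitute $\K$ for $K$, and write $N_\sigma$ as a sum of two squares $(ar+a's)^2$. We apply (\ref{cs}) with $S=\K-1$ and $Z=(a+a'\K)Y$ for each square, and with $S=6-\K$ and $Z=(6-\K)Y$ for the last term. Since $\lan Y,e_j\ran=(w_j+z_j)/12$ and $\lan\K Y,e_j\ran=(w_j-z_j)/2$, we get
$$24\lan\K(\K-1)^{-1}Y,Y\ran\ge\sum_jQ_{\sigma,j},$$
where, omitting the index $j$,
$$Q_{\sigma}=\frac{24}5\Big[\frac{1}{k-1}N_\sigma\Big(\frac{w+z}{12},\frac{w-z}2\Big)+\frac{\sigma z^2}{6-k}\Big].$$
Expanding and completing squares, we find
\begin{align*}
Q_1&=\frac{(6-k)w^2-2(6-k)wz+(3k+6)z^2}{k\tau}
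=\frac{2w^2}{\rho}+\frac{2z^2}{\tau}+\frac{\big((6-k)w-(6+k)z\big)^2}{(6+k)k\tau},\\
Q_2&=\frac{(6-k)w^2-4(6-k)wz+(5k+18)z^2}{k\tau}
=\frac{w^2}{\kappa}+\frac{5k+18}{k\tau}(z-\ep w)^2 .\qedhere
\end{align*}
\end{proof}

For the rest of this subsection $P$ is any form of the shape (\ref{P}); its coefficients need not be given by (\ref{coef}). On the plane $\Pi=\{t\in\R^3:t_1+t_2+t_3=0\}$ we define
\begin{align}
P^0(t)&=\pi_1t_1^2+\pi_2t_2^2+\pi_3t_3^2,\notag\\
P^-(t)&=P^0(t)-\frac{\tau_1}8\big[3t_1^2+\phi^-(t_2-t_3)^2\big],\label{Pm}\\
P^+(t)&=P^0(t)+\kappa_1\Big[(3-2\ep_1)t_1^2-\Big(\phi^++\frac23\ep_1\phi^-\Big)(t_2-t_3)^2\Big],\label{Pp}
\end{align}
where
\begin{equation}\label{phi}
\phi^+=\frac{\rho_2}{2(p_3+\rho_2)}+\frac{\rho_3}{2(p_2+\rho_3)},\qquad
\phi^-=\frac{\tau_2}{2(p_3-2\tau_2)}+\frac{\tau_3}{2(p_2-2\tau_3)} .
\end{equation}

\begin{defi}
The pair $(k,P)$ is \textbf{admissible} if

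(A1) $p_i>2\tau_j$ for all $i,j$;

(A2) the form $\sum_j(p_j-\rho_j)t_j^2+\big(\sum_j\sqrt{\rho_j}\,t_j\big)^2$ is positive definite on $\R^3$;

(A3) $P^-$ and $P^+$ are positive definite on $\Pi$, and the same holds after any permutation of the indices $1,2,3$.
\end{defi}

Admissibility is an open condition on $k\in[1,6]^3$ and the six coefficients of $P$. It implies that $P$ is positive definite on trace-free matrices.

\begin{pro}\label{red}
If $1<\K<6$ and $(k,P)$ is admissible, then
$$\sum_\al K_\al P(h_\al)+\Cr(b,c)\ge0.$$
\end{pro}

\begin{proof}
Put $w_j=6b_j+c_j$ and $z_j=6b_j-c_j$, so that
\begin{equation}\label{pol}
24\,\Cr(b,c)=\Cr(w,w)-\Cr(z,z).
\end{equation}
Let $\ell$ be a linear function on trace-free symmetric matrices. The vector $Y=\sum_{\al\le4}\la_\al\ell(h_\al)\bar e_\al$ satisfies
$$\lan\K(\K-1)^{-1}Y,Y\ran\le\sum_\al K_\al\ell(h_\al)^2,$$
and the numbers attached to it in Lemma \ref{cost} are $\ell(w_j)$ and $\ell(z_j)$. We use (\ref{c1}) when $\ell$ is an off-diagonal entry. We write the diagonal part $P^0$ of $P$ as a sum of two squares $\ell^2$ and use (\ref{c2}) for these. With (\ref{pol}) this yields
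$$24\Big(\sum_\al K_\al P(h_\al)+\Cr(b,c)\Big)\ge F_0+F_1+F_2+F_3,$$
where the four forms involve disjoint sets of entries of $w$ and $z$. We now write them out and show that each is nonnegative.

The form $F_0$ involves $(r_1,r_2,r_3)=(w_{1,23},w_{2,13},w_{3,12})$ and the corresponding entries $r_j'$ of $z$:
\begin{align*}
F_0&=\sum_j\frac{2p_j}{\rho_j}r_j^2+4\sum_{j<l}r_jr_l+\sum_j\frac{2p_j}{\tau_j}r_j'^2-4\sum_{j<l}r_j'r_l'\\
&\ge2\sum_j\frac{p_j-\rho_j}{\rho_j}r_j^2+2\Big(\sum_jr_j\Big)^2+2\sum_j\frac{p_j-2\tau_j}{\tau_j}r_j'^2 .
\end{align*}
It is nonnegative by (A1) and (A2).

The form $F_1$ involves the diagonal $t\in\Pi$ of $w_1$, the entries $a_2=w_{2,12}$ and $a_3=w_{3,13}$, and the corresponding entries $t',a_2',a_3'$ of $z$. The contribution of $t,a_2,a_3$ to $\Cr(w,w)$ is
\begin{align*}
\Gamma(t,a)&=2\big(t_1^2+a_2^2+a_3^2+2t_2a_2+2t_3a_3\big)+(t_1+a_2+a_3)^2\\
&=3t_1^2+2a_2^2+2a_3^2+(a_2+a_3)^2+2(t_2-t_3)(a_2-a_3),
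\end{align*}
and
\begin{align*}
F_1={}&\frac{P^0(t)}{\kappa_1}+\frac{5k_1+18}{k_1\tau_1}P^0(t'-\ep_1t)+\Gamma(t,a)-\Gamma(t',a')\\
&+\frac{2p_3}{\rho_2}a_2^2+\frac{2p_2}{\rho_3}a_3^2+\frac{2p_3}{\tau_2}a_2'^2+\frac{2p_2}{\tau_3}a_3'^2 .
\end{align*}
We drop $(a_2+a_3)^2$, use $(a_2'+a_3')^2\le2a_2'^2+2a_3'^2$, and minimize over $a_2,a_3,a_2',a_3'$, which is possible by (A1). With $R(t)=3t_1^2+\phi^-(t_2-t_3)^2$ the result is
$$F_1\ge\frac{P^0(t)}{\kappa_1}+\frac{5k_1+18}{k_1\tau_1}P^0(t'-\ep_1t)+3t_1^2-\phi^+(t_2-t_3)^2-R(t').$$
Since $1-\frac32\ep_1=\frac{8k_1}{5k_1+18}$ lies in $(0,1)$, convexity of $R$ gives
$$R(t')\le\frac{5k_1+18}{8k_1}R(t'-\ep_1t)+\frac23\ep_1R(t).$$
Therefore, by (A3),
$$F_1\ge\frac{P^+(t)}{\kappa_1}+\frac{5k_1+18}{k_1\tau_1}P^-(t'-\ep_1t)\ge0 .$$
The forms $F_2$ and $F_3$ are obtained from $F_1$ by permuting the indices.
\end{proof}

\subsection{Positivity lemmas}
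From now on the coefficients of $P$ are given by (\ref{coef}). Condition (A1) always holds, because $p_i\ge5$ and $\tau_j=7-k_j-6/k_j\le7-2\sqrt6<5/2$.

\begin{lem}\label{A2}
If $k$ is not exceptional, then (A2) holds.
\end{lem}

\begin{proof}
For $\{i,j,l\}=\{1,2,3\}$ put $d_j=p_j-\rho_j=k_i+k_l-k_j-5+24/k_j$. Then
\begin{equation}\label{dd}
d_i+d_j=2k_l+\frac{24}{k_i}+\frac{24}{k_j}-10\ge\frac{4(6-k_j)}{k_j},
\end{equation}
and $d_i+d_j>0$ because $k$ is not exceptional.

\textbf{Case I.} All $d_j\ge0$. At most one of them vanishes, and for that index $\rho_j=p_j>0$. So the form is positive definite.

\textbf{Case II.} One of them is negative, say $d_1=-\delta<0$. For $j=2,3$ we have $\delta\le7-k_2-k_3\le6-k_j$. By (\ref{dd}), $d_j\ge\delta(1+4/k_j)>0$, and hence
$$\frac{\delta\rho_j}{d_j}\le\frac{(k_j-1)(k_j+6)}{k_j+4}<k_j+1 .$$
The form is positive definite on $\{t_1=0\}$, and its determinant is
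$$d_1d_2d_3\Big(1+\sum_j\frac{\rho_j}{d_j}\Big)=d_2d_3\Big(p_1-\frac{\delta\rho_2}{d_2}-\frac{\delta\rho_3}{d_3}\Big).$$
This is positive, since $p_1\ge k_2+k_3+3$.
\end{proof}

To prove (A3) we replace $P^\pm$ by smaller forms with simpler coefficients. Write $y_j=1/k_j$, so that $\tau_j=7-k_j-6y_j$, and put
\begin{equation}\label{gmn}
\begin{gathered}
\gamma=2k_1+4-6y_1,\qquad \omega=\frac{\tau_1(\tau_2+\tau_3)}{32},\\
\mu=\frac{35}{144}\big[(1-y_2)(k_3+3)+(1-y_3)(k_2+3)\big].
\end{gathered}
\end{equation}

\begin{lem}\label{low}
For all $k\in[1,6]^3$,
$$P^-\ge L^-:=P^0-\frac38\tau_1t_1^2-\omega(t_2-t_3)^2,\qquad
P^+\ge L^+:=P^0+\gamma t_1^2-\mu(t_2-t_3)^2 .$$
\end{lem}

\begin{proof}
Put $N=k_1+18y_3\ge4$, so that $p_3=N+k_2$. Then
$$p_3-2\tau_2=N+3k_2+12y_2-14\ge2 .$$
Likewise $p_2-2\tau_3\ge2$. Thus $\phi^-\le(\tau_2+\tau_3)/4$, which gives $P^-\ge L^-$. Next,
$$\kappa_1(3-2\ep_1)-\gamma=\frac{(k_1-1)(6-k_1)^2}{k_1(9k_1-6)}\ge0 .$$
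It remains to show that $\kappa_1(\phi^++\frac23\ep_1\phi^-)\le\mu$. By (\ref{phi}) and the symmetry in the indices $2$ and $3$, this follows from
\begin{equation}\label{goal}
\frac{\kappa_1}2\Big[\frac{6+k_2}{p_3+\rho_2}+\frac23\ep_1\frac{6-k_2}{p_3-2\tau_2}\Big]\le\frac{35}{144}(k_3+3).
\end{equation}

Let $\bar N=\min\{N,20\}$. We claim that
\begin{equation}\label{two}
\frac{6+k_2}{p_3+\rho_2}\le\frac7{\bar N+1},\qquad \frac{6-k_2}{p_3-2\tau_2}\le\frac{21}{2(\bar N+1)} .
\end{equation}
For the first inequality, note that $p_3+\rho_2\ge\bar N+2k_2+5-6y_2$. The function
$$7(\bar N+2k_2+5-6/k_2)-(\bar N+1)(6+k_2)$$
is concave in $k_2$, and it takes the values $0$ and $100-5\bar N\ge0$ at $k_2=1$ and $k_2=6$. For the second, the function
$$21(\bar N+3k_2+12/k_2-14)-2(\bar N+1)(6-k_2)$$
increases with $\bar N$. At $\bar N=4$ it equals $73k_2+252/k_2-270$, which is positive because $73\cdot252>135^2$. This proves (\ref{two}).

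By (\ref{two}), the left side of (\ref{goal}) is at most $\frac{7G}{2(\bar N+1)}$, where
$$G=\kappa_1(1+\ep_1)=\frac{(k_1-1)(k_1+10)}{3k_1-2}.$$
We have $G\le5$ because $k_1\le6$, and $9G\le5(k_1+4)$ because $6k_1^2-31k_1+50>0$. If $N\ge20$, the left side of (\ref{goal}) is at most $5/6$, while the right side is at least $35/36$. If $N\le20$, then
$$\bar N+1=(k_1+4)+(18y_3-3)\ge\frac G5(6+18y_3),$$
and the left side of (\ref{goal}) is at most $\frac{35k_3}{12(k_3+3)}$. Since $12k_3\le(k_3+3)^2$, (\ref{goal}) follows.
\end{proof}

\begin{lem}\label{A3}
If $k$ is not exceptional, then $L^-$ and $L^+$ are positive definite on $\Pi$. Consequently (A3) holds.
\end{lem}

\begin{proof}
A form $\sum_iq_it_i^2$ is positive definite on $\Pi$ if and only if
\begin{equation}\label{crit}
q_2+q_3>0\qquad\text{and}\qquad \sigma_2:=q_1q_2+q_1q_3+q_2q_3>0 .
\end{equation}
On $\Pi$ we have $(t_2-t_3)^2=2t_2^2+2t_3^2-t_1^2$. So $L^\pm$ are of this shape, with coefficients
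\begin{equation}\label{trip}
\begin{aligned}
L^-&:\quad\big(\pi_1-\tfrac38\tau_1+\omega,\ \pi_2-2\omega,\ \pi_3-2\omega\big),\\
L^+&:\quad\big(\pi_1+\gamma+\mu,\ \pi_2-2\mu,\ \pi_3-2\mu\big).
\end{aligned}
\end{equation}

\textbf{Step I.} Reduction to finitely many cases.

We have $\pi_i=\frac{63}5(y_j+y_l-y_i)+k_i(1-\frac{18}5y_jy_l)$. Regard $(k_j,y_j)$ as a free point of $\R^2$. By (\ref{gmn}), every entry in (\ref{trip}) is an affine function of each of these three points when the other two are fixed. Moreover the arc $\{(s,1/s):1\le s\le6\}$ lies in the triangle with vertices
$$\vA=(1,1),\qquad\vB=(\tfrac{12}7,\tfrac27),\qquad\vC=(6,\tfrac16),$$
as the convex combination
\begin{equation}\label{bary}
\Big(s,\frac1s\Big)=\frac{(6-s)^2}{25s}\,\vA+\frac{7(s-1)(6-s)}{25s}\,\vB+\frac{6(s-1)^2}{25s}\,\vC
\end{equation}
shows. Expanding the second and third points by (\ref{bary}), we write $L^\pm$ as a convex combination of the forms in which these points are vertices $\mathsf Y,\mathsf Z$. When $\{\mathsf Y,\mathsf Z\}\neq\{\vA,\vC\}$ we also expand the first point into vertices $\mathsf X$. When $\{\mathsf Y,\mathsf Z\}=\{\vA,\vC\}$ we leave the first point on the arc. By symmetry, the order of $\mathsf Y$ and $\mathsf Z$ does not matter.

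\textbf{Step II.} The cases $\{\mathsf Y,\mathsf Z\}\neq\{\vA,\vC\}$.

At the vertices $\vA,\vB,\vC$ we have $\tau=0,\frac{25}7,0$ and $\gamma=0,\frac{40}7,15$. The exact values of $\pi_1$ and $\mu$ are as follows, and those of $\pi_2,\pi_3$ are obtained by permuting the three vertices.
$$
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|cccccc}
\mathsf{YZ}&\vA\vA&\vA\vB&\vA\vC&\vB\vB&\vB\vC&\vC\vC\\ \hline
\pi_1,\ \mathsf X=\vA&10&\frac{25}7&\frac52&-\frac{230}{49}&-\frac{85}{14}&-\frac{15}2\\
\pi_1,\ \mathsf X=\vB&\frac{120}7&\frac{615}{49}&\frac{165}{14}&\frac{1650}{343}&\frac{345}{98}&\frac{15}7\\
\pi_1,\ \mathsf X=\vC&\frac{15}2&\frac{195}{14}&15&\frac{915}{98}&\frac{60}7&\frac{15}2\\ \hline
\mu&0&\frac{25}{36}&\frac{175}{216}&\frac{275}{168}&\frac{725}{288}&\frac{175}{48}
\end{array}
$$
The next two tables list the triples (\ref{trip}). Decimal entries have been rounded down, which can only decrease the forms.
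$$
\renewcommand{\arraystretch}{1.2}
\begin{array}{c|ccc}
L^-&\mathsf X=\vA&\mathsf X=\vB&\mathsf X=\vC\\ \hline
\vA\vA&(10,\,10,\,10)&(15.8,\,3.5,\,3.5)&(7.5,\,2.5,\,2.5)\\
\vA\vB&(3.5,\,3.5,\,17.1)&(11.6,\,-5.5,\,11.7)&(13.9,\,-6.1,\,11.7)\\
\vB\vB&(-4.7,\,12.5,\,12.5)&(4.2,\,3.2,\,3.2)&(9.3,\,3.5,\,3.5)\\
\vB\vC&(-6.1,\,11.7,\,13.9)&(2.5,\,2.7,\,8.5)&(8.5,\,2.1,\,8.5)\\
\vC\vC&\frac{15}2(-1,\,2,\,2)&(0.8,\,8.5,\,8.5)&(7.5,\,7.5,\,7.5)
\end{array}
$$
$$
\renewcommand{\arraystretch}{1.2}
\begin{array}{c|ccc}
L^+&\mathsf X=\vA&\mathsf X=\vB&\mathsf X=\vC\\ \hline
\vA\vA&(10,\,10,\,10)&(22.8,\,3.5,\,3.5)&(22.5,\,2.5,\,2.5)\\
\vA\vB&(4.2,\,2.1,\,15.7)&(18.9,\,-6.1,\,11.1)&(29.6,\,-7.5,\,10.3)\\
\vB\vB&(-3.1,\,9.2,\,9.2)&(12.1,\,1.5,\,1.5)&(25.9,\,0.2,\,0.2)\\
\vB\vC&(-3.6,\,6.7,\,8.8)&(11.7,\,-1.6,\,4.3)&(26,\,-2.9,\,3.5)\\
\vC\vC&\frac{185}{48}(-1,\,2,\,2)&(11.5,\,1.2,\,1.2)&(26.1,\,0.2,\,0.2)
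\end{array}
$$
For $(\mathsf X,\mathsf Y,\mathsf Z)=(\vA,\vC,\vC)$ both forms are positive multiples of $(t_2-t_3)^2$. Every other triple satisfies (\ref{crit}). Among those with a negative entry, the smallest value of $\sigma_2$ is $3.16$, attained at $(-3.6,6.7,8.8)$.

\textbf{Step III.} The case $\{\mathsf Y,\mathsf Z\}=\{\vA,\vC\}$.

Here we may take $k=(s,6,1)$ with $1\le s\le6$. Then $\omega=0$, $\mu<5/6$ and
$$\pi_1=\frac{2s}5+\frac{147}{10}-\frac{63}{5s},\qquad\pi_2=\frac{33}2-\frac9s,\qquad\pi_3=\frac{12}s-\frac{19}2 .$$
We have $L^-\ge P^0-\frac25\tau_1t_1^2$. For the latter form $q_2+q_3=7+3/s$ and
$$\sigma_2=\frac{7(6-s)^2(16s-11)}{20s^2}.$$
So $L^-$ is nonnegative, and it is positive definite for $s<6$. Similarly $L^+\ge P^0+\gamma t_1^2-\frac56(t_2-t_3)^2$. For the latter form $q_2+q_3=\frac{11}3+\frac3s$ and
$$60s^2\sigma_2=528(s-1)(s-5)^2+599s^2-2346s+3372 .$$
This is positive because $1173^2<599\cdot3372$. So $L^+$ is positive definite.

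\textbf{Step IV.} Conclusion.

All terms of the convex combination in Step I are nonnegative. A term can be degenerate only if its three points are $\vA,\vC,\vC$ in some order. If some $k_j$ lies in $(1,6)$, then by (\ref{bary}) a term of a different kind has positive weight. If all $k_j\in\{1,6\}$, there is only one term, and it is nondegenerate because $k$ is not exceptional. Hence $L^\pm$ are positive definite. Since a permutation of a non-exceptional triple is non-exceptional, (A3) follows from Lemma \ref{low}.
\end{proof}

\subsection{The pointwise inequality}

\begin{pro}\label{point}
If $1\le\K\le6$, then $\T\ge0$. If $\T=0$, then either all $h_\al$ vanish or $k$ is exceptional.
\end{pro}

\begin{proof}
For $0<s<1$ put $\K_s=(1-s)\K+2s$. Then $1<\K_s<6$, the bases $\bar e_i$ and $e_j$ serve for $\K_s$ as well, and the triple $k(s)$ of $\K_s$ lies in $(1,6)^3$. Let $P_s$ be the form with the coefficients (\ref{coef}) of $k(s)$. By Lemmas \ref{A2} and \ref{A3}, $(k(s),P_s)$ is admissible. We apply Proposition \ref{red} to $\K_s$, with the same $h_\al$, and let $s\to0$. This gives $\T\ge0$.

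If $k$ is not exceptional, then $(k,P)$ itself is admissible. By openness there is $\delta>0$ such that $(k(s),(1-\delta)P_s)$ is admissible for all small $s$. The same argument now gives $\T\ge\delta\sum_\al K_\al P(h_\al)$, and $P$ is positive definite.
\end{proof}

\section{Minimal graphs with Lipschitz constant at most \texorpdfstring{$\sqrt5$}{sqrt 5}}\label{s4}

\subsection{Tangent cones}
We collect the standard facts that reduce our theorems to smooth cones; compare \cite{fc,w,di}.

\begin{lem}\label{gmt}
Consider Lipschitz solutions with $\|df\|\le L$, for a fixed $L<\infty$.

(i) A locally uniform limit of such solutions is again one, and the graphs converge as varifolds, with multiplicity one.

(ii) Tangent cones at a point, and at infinity for an entire solution, exist and are graphs of cone-like solutions with $\|df\|\le L$. If a tangent cone at a point is a plane, the solution is real analytic near that point. If a tangent cone at infinity is a plane, the solution is affine linear.

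(iii) If the graph of a cone-like solution on $\R^n$ is invariant under translations along a line, then it is the orthogonal product of that line and a cone congruent to the graph of a cone-like solution on $\R^{n-1}$ with $\|df\|\le L$.

(iv) Cone-like solutions are linear for $n\le3$, and real analytic away from the origin for $n=4$.
\end{lem}

\begin{proof}
(i) By Allard's compactness theorem \cite{a}, any subsequence of the graphs subconverges to a stationary integral varifold supported in the limit graph. The function $v^{-1}$ extends continuously to all $n$-planes, and on each graph $\int_M\zeta(x)v^{-1}=\int\zeta\,dx$ for $\zeta\in C_c(\Omega)$. This identity passes to the limit and forces the multiplicity to be one.

(ii) This follows from (i), the monotonicity formula, Allard's regularity theorem \cite{a,si} and Morrey's analyticity theorem \cite{mo}.

(iii) Let $M$ be the graph and let $V=(x_0,y_0)$ span the line; then $x_0\ne0$. The map $x\mapsto(x,f(x))$ induces a bijection $\R^n/\R x_0\to M/\R V$ with Lipschitz constant at most $\sqrt{1+L^2}$. Identify these quotients with $\R^n\cap x_0^\perp$ and $M\cap V^\perp$. The inverse bijection is then the orthogonal projection. So the stationary cone $M\cap V^\perp$ is a graph over $\R^n\cap x_0^\perp$ with Lipschitz constant at most $L$.

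(iv) A tangent cone of a cone at a point other than the vertex is invariant along a line. By (ii) and (iii), if all cone-like solutions on $\R^{n-1}$ are linear, then those on $\R^n$ are analytic away from the origin. For $n=1,2$ the link is then a pair of antipodal points or a great circle. For $n=3$, a cone-like solution that is smooth away from the origin is linear by \cite{b,fc}.
\end{proof}

\subsection{The characterization of the Lawson-Osserman cone}

\begin{proof}[Proof of Theorem \ref{t1}]
By Lemma \ref{gmt}, $f$ is analytic away from the origin, and Section \ref{s2} applies. By (\ref{intT}) and Proposition \ref{point}, $\T\equiv0$, and equality holds in Lemma \ref{gap}. Suppose that $f$ is not linear. Then $D^2f\ne0$ on a dense open set, and $k$ is exceptional on this set.

\textbf{Step I.} The Jordan angles are those of the Lawson-Osserman cone.

Since $1\le\K\le6$, a unit vector $e$ with $\lan\K e,e\ran\in\{1,6\}$ is an eigenvector of $\K$. So where $k$ is exceptional, $e_1,e_2,e_3$ are eigenvectors of $\K$, and then so is $\xi$. Equivalently, $x$ is an eigenvector of $df^Tdf$, and the eigenvalues on $x^\perp$ are $5,5,0$. By continuity this holds for all $x\ne0$.

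The Euclidean gradient of $\frac12|f|^2$ is $df^Tdf(x)$, which is radial. Hence $|f|=\la_0|x|$ for a constant $\la_0$, and the singular values of $df$ are $\sqrt5,\sqrt5,0,\la_0$. The coordinate functions are harmonic on $M$, so applying $\frac12\Delta_M$ to $|f|^2-\la_0^2|x|^2=0$ gives
$$0=\sum_i\frac{\la_i^2-\la_0^2}{1+\la_i^2}=\frac{5-\la_0^2}3-\la_0^2 .$$
Thus $\la_0=\sqrt5/2$.

\textbf{Step II.} The map $|x|f$ is quadratic.

On $S^3$ we now have $|\n^{S^3}f|^2=10=8|f|^2$. By Lemma \ref{gap}, only the eigenvalues $3$ and $8$ occur in $f|_{S^3}$. Integrating over $S^3$, we see that the part with eigenvalue $3$ vanishes. Therefore
$$f(x)=\frac{\sqrt5}2\,\frac{\Phi(x)}{|x|},$$
where $\Phi:\R^4\to\R^m$ is a homogeneous quadratic map with $|\Phi(x)|=|x|^2$. For $|x|=1$, the operator $d\Phi^Td\Phi$ has the eigenvalue $4$ on $x$ and the eigenvalues $4,4,0$ on $x^\perp$.

\textbf{Step III.} $\Phi$ is the Hopf map.

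For $y\in\R^m$ let $A_y$ be the symmetric operator on $\R^4$ with $\lan A_yx,x\ran=\lan y,\Phi(x)\ran$. Its eigenvalues lie in $[-|y|,|y|]$. Hence $\tr A_y^2\le4|y|^2$, with equality if and only if $A_y^2=|y|^2I$. The set $W$ where equality holds is the null space of a nonnegative quadratic form, so it is a linear subspace of $\R^m$.

Differentiating $|\Phi|^2=|x|^4$ twice at a unit vector $x$ gives
$$A_{\Phi(x)}=I+2xx^T-\tfrac12\,d\Phi^Td\Phi .$$
By Step II this operator has the eigenvalues $1,-1,-1,1$. So $\Phi$ takes its values in $W$. For $y\in W$ we have $|d\Phi^Ty|=2|A_yx|=2|y|$, and therefore $\dim W=\operatorname{rank}d\Phi=3$.

An orthonormal basis of $W$ thus gives three anticommuting symmetric involutions $A_1,A_2,A_3$ of $\R^4$. The operators $A_2$ and $A_3$ interchange the two eigenspaces of $A_1$. If we identify these eigenspaces by means of $A_2$, then in a suitable orthonormal basis
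$$A_1=\begin{pmatrix}I&0\\0&-I\end{pmatrix},\qquad
A_2=\begin{pmatrix}0&I\\I&0\end{pmatrix},\qquad
A_3=\begin{pmatrix}0&B\\B^T&0\end{pmatrix},$$
with $B\in O(2)$ and $B+B^T=0$. So $B$ is a rotation by $\pm\pi/2$, and up to a sign the components of $\Phi$ are those of $H$.
\end{proof}

\subsection{The Bernstein theorem and regularity}
For optimality we use the entire graphs of Ding and Yuan \cite{d-y}. We need their Lipschitz constant, so we repeat the phase plane construction of \cite{d-y,x-y-z} with an explicit invariant region.

\begin{pro}\label{ex}
There is a smooth entire solution $f:\R^4\to\R^3$ with $\|df\|\le\sqrt5$ that is not affine linear.
\end{pro}

\begin{proof}
Let $f(x)=\varphi(\log|x|)H(x)/|x|$, and put $\psi=\varphi'$ and $u=4\varphi^2$. With $r=|x|$ and $F(r)=r\varphi(\log r)$, the area of the graph is a constant multiple of $\int r(r^2+4F^2)\sqrt{1+F'^2}\,dr$. The graph is $U(2)$-invariant, and it is minimal if and only if the Euler-Lagrange equation of this integral holds (see \cite{d-y}), that is,
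$$\varphi'=\psi,\qquad\psi'=-\psi-\big(1+(\varphi+\psi)^2\big)\frac{(u+3)\psi-(5-u)\varphi}{1+u}.$$

We claim that the compact region
$$\mathcal R=\big\{0\le\varphi\le\sqrt5/2,\ \ 0\le\psi\le(1-u/5)\varphi\big\}$$
is forward invariant. Its two corners are equilibria. Let $0<u<5$. On the lower boundary, $\psi'>0$. The upper boundary has slope $1-3u/5$, and on it
$$\frac{\psi'}{\varphi'}=-1+(2-u)\chi,\qquad \chi=\frac{1+u(1-u/10)^2}{1+u}\in\big[\tfrac13,1\big].$$
Both $2-u$ and $(2-u)/3$ are less than $2-3u/5$, so $\psi'/\varphi'<1-3u/5$. This proves the claim.

The origin is a saddle with eigenvalues $1$ and $-5$. As $\delta\to0^+$, the forward orbits of the points $(\delta,0)\in\mathcal R$ accumulate on a branch of its unstable manifold, which therefore lies in $\mathcal R$. This branch is a nonzero solution defined for all $t\in\R$, with $\varphi,\psi=O(e^t)$ as $t\to-\infty$. The corresponding map $f$ is $C^1$, with $df(0)=0$. Its graph is stationary across the origin, so $f$ is analytic by Lemma \ref{gmt}(ii), and it is not affine linear. The singular values of $df$ are $2\varphi,2\varphi,\varphi+\psi,0$, and in $\mathcal R$ they are all at most $\sqrt5$.
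\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
If $\sup\|df\|<\sqrt5$, a tangent cone at infinity is a plane by Theorem \ref{t1}, and $f$ is affine linear by Lemma \ref{gmt}(ii). It follows that the solution in Proposition \ref{ex} has $\sup\|df\|=\sqrt5$. For $m>3$ we add zero components to it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
Statement (ii) and the analyticity in (i) follow from Theorem \ref{t1} and Lemma \ref{gmt}(ii). If the estimate in (i) failed, rescaling would give solutions $f^{(j)}$ on the unit ball with $f^{(j)}(0)=0$, $\|df^{(j)}\|\le L$ and $|D^2f^{(j)}(0)|\to\infty$. A subsequence converges to a Lipschitz solution with $\|df\|\le L$, which we know to be smooth. By Lemma \ref{gmt}(i) and Allard's theorem the convergence is smooth near the origin, a contradiction.

Finally, suppose that the singular set in (iii) has dimension greater than $n-5$. By Lemma \ref{gmt}(i) and (ii), Federer's dimension reduction \cite[Appendix A]{si} applies. It yields a nonlinear cone-like solution with $\|df\|\le L$ whose graph is invariant under translations along an $(n-4)$-dimensional subspace. Repeated use of Lemma \ref{gmt}(iii) gives a nonlinear cone-like solution on $\R^4$ with $\|df\|\le L<\sqrt5$, which contradicts Theorem \ref{t1}.
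\end{proof}

\end{document}
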